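# The parametric h-principle for Lagrangian caps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eliashberg and Murphy proved that a formal Lagrangian embedding with a loose negative end, in dimension $2n\ge 6$, can be deformed to a Lagrangian embedding. We prove the parametric version, with any number of parameters and with $C^0$ control. In particular, such Lagrangians are classified up to compactly supported Hamiltonian isotopy by formal data and flux. We deduce a parametric h-principle and the same classification for closed Lagrangians in symplectic manifolds with an overtwisted negative end. The proof does not use the Eliashberg–Murphy theorem and never creates a double point.

## 1. Introduction

### Previous results

Eliashberg and Murphy [EM, Theorem 2.2] proved an existence h-principle for Lagrangian embeddings $L^n\to X^{2n}$, $n\ge3$, with a loose negative end and prescribed action class. For $n=3$ they assumed infinite Gromov width. Yoshiyasu [Y] extended their method to six-manifolds of finite width. Lazarev [La] proved an existence h-principle for regular caps in Weinstein cobordisms. Murphy [M2] deduced from [EM] an existence h-principle for closed exact Lagrangians in symplectizations of overtwisted contact manifolds. For $n=2$, Dimitroglou Rizell [DR] proved an existence result for concordances after stabilizing the ends.

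These are all existence theorems. They do not say whether two formally isotopic Lagrangians are Lagrangian isotopic. To my knowledge, neither this uniqueness statement nor its higher-parameter versions were known. We prove them here for all $n\geq 3$.

### Definitions

Throughout, $(X,\omega)$ has dimension $2n\ge6$ and $L$ is a connected $n$-manifold. Neither has boundary.

A *formal Lagrangian embedding* is a proper embedding $f:L\to X$ with a path of injective bundle maps $F^\sigma:TL\to f^*TX$, $\sigma\in[0,1]$, such that $F^0=df$ and $F^1$ has Lagrangian image. It is *genuine* where $F^\sigma$ is independent of $\sigma$.

All families are smooth and have compact parameter space. **A family of formal Lagrangian embeddings is always assumed to be genuine and independent of the parameter outside a compact subset of $L$.** Thus all isotopies have compact support.

The *flux form* of an isotopy $f_r$, $r\in[0,1]$, is
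$$\mathrm{Fl}(f_\bullet)=\int_0^1\omega(\partial_rf_r,\,df_r(\cdot))\,dr\in\Omega^1_c(L).$$
Write $\beta\equiv\beta'$ if $\beta-\beta'$ is the differential of a compactly supported function. Flux is additive under concatenation. Stokes' theorem gives three further properties:

- $d\,\mathrm{Fl}(f_\bullet)=f_1^*\omega-f_0^*\omega$.
- Up to $\equiv$, flux is invariant under homotopies with fixed endpoints.
- If $\omega=d\theta$, then $\mathrm{Fl}(f_\bullet)\equiv f_1^*\theta-f_0^*\theta$.

A Lagrangian isotopy is *exact* if its flux over every time interval is $\equiv0$. Equivalently, it is induced by a compactly supported Hamiltonian isotopy.

We say that $f$ has a *loose end* if there are a contact manifold $(Y^{2n-1},\alpha)$, a connected loose Legendrian $\Lambda\subset Y$, and a symplectic embedding
$$\iota_Y:((0,1]\times Y,d(t\alpha))\to X$$
with the following property. For each compact $K\subset Y$ and all sufficiently small $t>0$, the restriction of $\iota_Y$ to $(0,t]\times K$ is proper, and the preimage of $f(L)$ under this restriction is $(0,t]\times(\Lambda\cap K)$.

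This condition is unaffected by changing $f$ on a compact set. It holds under the hypothesis of [EM]: take $Y$ to be the contact slice with the other components of the Legendrian boundary removed. It also holds for the complement of a conical singular point with loose link.

### Results

**Theorem A.** *Let $S$ be a compact manifold, possibly with boundary, and let $S_0\subset S$ be closed. Let $(f_s,F_s^\sigma)$, $s\in S$, be a family of formal Lagrangian embeddings with a loose end. Let $\beta_s$ be a family of 1-forms, supported in a common compact subset of $L$, with $d\beta_s=f_s^*\omega$. Suppose that for $s$ near $S_0$ the embedding is genuine and $\beta_s=0$.*

*Then there is a family of formal Lagrangian embeddings $(f_{s,r},F^\sigma_{s,r})$, $r\in[0,1]$, starting at the given one, such that:*

1. *it is independent of $r$ for $s$ near $S_0$;*
2. *it is genuine for $r=1$;*
3. *$\beta_s+\mathrm{Fl}(f_{s,\bullet})\equiv0$ for every $s$.*

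*Moreover, let $d$ be a metric inducing the topology of $X$ such that $\operatorname{diam}\iota_Y((0,t]\times K)\to0$ as $t\to0$ for every compact $K$. Then $\sup d(f_{s,r},f_s)$ can be made arbitrarily small.*

The pair $(\omega,\beta_s)$ represents a relative action class, and (3) says that this class is realized. The case where $S$ is a point is the existence h-principle of [EM]. We make no assumption on the Gromov width, fundamental group or exactness of $X$.

An *overtwisted negative end* of $X$ is a proper symplectic embedding $((0,1]\times Y,d(t\alpha))\to X$, where $Y^{2n-1}$ is closed, connected and overtwisted in the sense of [BEM]. Let $\mathbb D^j$ be the closed unit $j$-disc.

**Theorem B.** *Let $X$ be connected with an overtwisted negative end, and let $L$ be closed. Then conclusions (1)–(3) of Theorem A hold for $(S,S_0)=(\mathbb D^j,\partial\mathbb D^j)$, for every $j\ge0$, without the loose end hypothesis.*

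Corollaries 1 and 2 hold both for embeddings with a loose end and in the setting of Theorem B.

**Corollary 1 (classification).** *Two Lagrangian embeddings that agree outside a compact set are related by a compactly supported Hamiltonian isotopy if and only if they are joined by a formal Lagrangian isotopy with flux $\equiv0$.*

Fix a proper embedding $f_*$ that is Lagrangian outside a compact set. Let $\mathcal F$ be the space of formal Lagrangian embeddings that are genuine and equal to $f_*$ outside a compact set. Give it the direct limit of the $C^\infty$ topologies over these compact sets.

**Corollary 2 (homotopy type).**

*(a) The inclusion of the genuine embeddings into $\{(f,F)\in\mathcal F:[f^*\omega]=0\in H^2_c(L;\mathbb R)\}$ is a weak homotopy equivalence.*

*(b) Suppose $\omega=d\theta$. Let $\gamma$ be a closed 1-form on $L$ equal to $f_*^*\theta$ outside a compact set. Then the inclusion into $\mathcal F$ of the genuine embeddings with $f^*\theta\equiv\gamma$ is a weak homotopy equivalence.*

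For example, let $L$ be closed and let $X$ be the symplectization of a closed connected overtwisted contact manifold of dimension at least 5. Then the space of exact Lagrangian embeddings $L\to X$ is weakly equivalent to the space of formal ones.

For the caps that motivated [EM] we obtain the following.

**Corollary 3.** *Let $B^{2n}\subset\mathbb C^n$ be the closed unit ball, $n\ge3$. Consider two exact Lagrangian embeddings of a compact connected manifold into $\mathbb C^n\setminus\operatorname{int}B^{2n}$. Suppose that they agree and are conical near the boundary, which is a connected loose Legendrian in $\partial B^{2n}$. If they are formally isotopic relative to a neighbourhood of the boundary, then their images are related by a Hamiltonian isotopy with compact support in $\mathbb C^n\setminus B^{2n}$.*

### Method

The problem reduces to approximating the graph of an arbitrary 1-form by an embedded Lagrangian. This takes three steps.

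- Modulo exact forms, every 1-form is $C^0$-close to a sum of elementary forms supported in disjoint boxes (§3).
- Suppose a Lagrangian avoids the conormal bundles of certain circles in a box. We call this a *gate*. Then an explicit isotopy makes the Lagrangian follow the elementary form in that box (§4).
- Every cross-section of a loose end is a gate (§2). The end can be made thin and dragged through all the boxes (§5).

In the model cotangent bundle, the boxes and gates do not depend on $s$. Only finitely many real coefficients and one function do, so parameters cause no additional difficulty.

The first step uses the oscillations of holonomic approximation and convex integration [G, EMi]. The second is in the spirit of symplectic folding [LM]. The thinning is analogous to Murphy's shrinking of loose charts [M1]. The reduction of Theorem B to a loose unknot follows the idea of [M2].

## 2. Preliminaries

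On a cotangent bundle $\pi:T^*M\to M$ we use $\lambda=p\,dq$ and $\omega_0=d\lambda$. The Hamiltonian flow $\phi^\rho_H$ is given by $\dot q=H_p$, $\dot p=-H_q$. If $k$ is a map into $T^*M$ and $\beta$ is a 1-form on $M$, then $k+\beta$ denotes $k$ followed by fibrewise translation by $\beta$. On $J^1\mathbb R^{n-1}$ we use the contact form $dz-y\,dx$.

We use two known h-principles.

**(Gr) Totally real embeddings** ([G, §2.4.5], [EMi, §19.4]). Fix an almost complex structure on $X$. Consider a compact family of pairs $(f_s,F^\sigma_s)$ as above, where $F^1_s$ is only required to be totally real. It is homotopic through such families to one with $F_s^\sigma=df_s$. The underlying isotopy can be chosen arbitrarily $C^0$-small. The homotopy can be fixed on any closed subset of $S\times L$ near which $F^\sigma_s=df_s$ already holds.

**(Mu) Loose Legendrians** ([M1]; see [CE, Chapter 7] and [EM, Proposition 2.1]). Consider properly embedded connected submanifolds of a contact manifold of dimension at least 5.

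- (a) A formal Legendrian embedding that is genuine outside a compact set is formally isotopic, with compact support, to a loose Legendrian embedding.
- (b) Two loose Legendrian embeddings that are formally isotopic with compact support are Legendrian isotopic with compact support.

As in [EM], $\Lambda\subset Y$ is loose if there is a contact embedding $J^1\mathbb R^{n-1}\to Y$ under which the preimage of $\Lambda$ is the universal loose plane. This is a Legendrian plane that agrees with the zero section outside a compact set.

Fix the following subsets of $\mathbb R^{n-1}$:
$$D=\{|x|\le5\},\qquad D^+=\{|x|\le6\},\qquad P=\{x:\operatorname{dist}(x,C)\le1\},$$
where $C$ is the circle of radius 3 about the origin in the $(x_1,x_2)$-plane. Fix a smooth nonzero function $g\ge0$, supported in $\operatorname{int}P$ and invariant under rotations of that plane. Put
$$\mu(x,y)=x_1y_2-x_2y_1 .$$
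Rotation invariance says that
$$\mu(x,dg(x))=0.\tag{2.1}$$

**Lemma 2.1.** *Let $\Lambda\subset Y$ be connected and loose. There is a coorientation-preserving contact embedding $J^1\mathbb R^{n-1}\to Y$ under which the preimage of $\Lambda$ is the image of a Legendrian embedding $\ell=(\ell_x,\ell_y,\ell_z)$ of $\mathbb R^{n-1}$ such that:*

1. *$\ell(x)=(x,0,0)$ outside a compact subset of $\operatorname{int}D$, $\ell_x(\operatorname{int}D)\subset\operatorname{int}D$, and $|\ell_y|,|\ell_z|<1$;*
2. *$\mu(\ell_x,\ell_y)\ne0$ wherever $\ell_x\in P$.*

*Proof.* After a contact dilation, the universal loose plane $\ell_0$ differs from the zero section only over a compact subset of $\{|x|<1\}$. It is loose in $J^1(\operatorname{int}D)$, because there is a diffeomorphism $\operatorname{int}D\to\mathbb R^{n-1}$ equal to the identity on the unit ball.

Let $\zeta$ be a cutoff function supported in $\{1<|x|<5\}$ and equal to 1 on $P$. Translate the $y$-coordinate of $\ell_0$ by $r\zeta(x)(x_1dx_2-x_2dx_1)$, $r\in[0,1]$. This compactly supported smooth isotopy ends in the complement of the closed set
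$$Z=\{x\in P,\ \mu(x,y)=0\}.$$
By homotopy lifting, it underlies a compactly supported formal Legendrian isotopy.

Apply (Mu)(a) in $J^1(\operatorname{int}D)\setminus Z$ to its endpoint. This gives a loose Legendrian embedding $\ell$ that avoids $Z$. By (Mu)(b) and contact isotopy extension, a compactly supported contactomorphism of $J^1(\operatorname{int}D)$ takes $\ell$ to $\ell_0$. Precompose the given chart with it.

Finally, change coordinates by $(x,y,z)\mapsto(x,ay,az)$, which preserves $Z$. A small $a\neq0$ of suitable sign gives the bounds in (1) and the correct coorientation. ∎

## 3. Approximation of 1-forms

A *box* in an $n$-manifold is an embedded copy $Q$ of $[-3,3]\times D^+$, with coordinates $(u,x)$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to 0 for $u\le-2$ and to 1 for $u\ge2$. On a box $Q_j$ write $g_j=g(x)$ and $\chi_j=\chi(u)$. The form $g_j\,d\chi_j$ has compact support in $\operatorname{int}Q_j$, and we extend it by zero.

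**Proposition 3.1.** *Let $M$ be a connected noncompact Riemannian $n$-manifold and $U\subset M$ a relatively compact open set. Let $\beta_s$, $s\in S$, be a family of 1-forms supported in a compact subset of $U$, and let $\delta>0$.*

*There are pairwise disjoint boxes $Q_1,\dots,Q_m\subset U$ of diameter less than $\delta$, smooth functions $\rho_j:S\to\mathbb R$, and a family of functions $H_s$ supported in a compact subset of $U$, such that*
$$\Big|\beta_s-dH_s-\sum_j\rho_j(s)\,g_j\,d\chi_j\Big|<\delta\ \text{ on }M,\qquad|\rho_j(s)\,dg_j|<\delta\ \text{ on }Q_j.\tag{3.1}$$
*If $\beta_s=0$, then $H_s=0$ and all $\rho_j(s)=0$.*

*Proof.* All estimates below are uniform in $s$, by compactness. Once the auxiliary choices have been made, everything that depends on $s$ is linear in $\beta_s$. This gives the last assertion. We make finitely many approximations, each with arbitrarily small $C^0$ error.

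**Step 1: approximation by $dH_s+G_s\,d\varphi$, where $\varphi$ is independent of $s$ and has no critical points.**

Since $M$ is connected and noncompact, it has a function $\varphi_0$ without critical points. Choose a vector field $V$ with $d\varphi_0(V)=1$. The form $\beta_s-\beta_s(V)\,d\varphi_0$ annihilates $V$. Use a partition of unity subordinate to flow boxes of $V$ to write it as a finite sum of terms $b_s\,dw$. In each term, $w$ is a function on an open set $O\subset U$ with $dw(V)=0$, and $b_s$ is supported in a fixed compact subset of $O$.

Start with $\varphi=\varphi_0$ and $G_s=\beta_s(V)$. We absorb the terms $b_s\,dw$ one at a time, keeping $d\varphi(V)>0$. Choose $\zeta\in C_c^\infty(O)$ equal to 1 near the supports of the $b_s$, and put
$$\varphi'=\varphi+a\zeta\sin Nw,\qquad G'_s=G_s+\frac{2b_s}{aN}\cos Nw .$$
Using $2\cos^2Nw=1+\cos2Nw$, we obtain
$$\begin{aligned}G'_s\,d\varphi'={}&G_s\,d\varphi+b_s\,dw+d\Big(a\zeta G_s\sin Nw+\frac{b_s}{2N}\sin2Nw\Big)\\&-a\zeta\sin(Nw)\,dG_s+\frac{2b_s}{aN}\cos(Nw)\,d\varphi-\frac{\sin2Nw}{2N}\,db_s .\end{aligned}$$
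Choose $a>0$ small and then $N$ large. The second line is then arbitrarily small. Also
$$d\varphi'(V)=d\varphi(V)+a\,d\zeta(V)\sin Nw>0$$
for small $a$, independently of $N$. This completes the induction. The resulting $G_s$ and $H_s$ are supported in a compact subset of $U$.

**Step 2: approximation of $G_s$ by products.**

Cover this compact set by charts in $U$ of diameter less than $\delta$, with coordinates of the form $(\varphi,x')$. Split $G_s$ by a partition of unity. Choose $\kappa\in C_c^\infty(\mathbb R)$ with $\int\kappa\cdot\int g=1$.

Convolve each piece with $\nu^{-n}\kappa(\varphi/\nu)g(x'/\nu)$ for small $\nu$, and replace the convolution by a fine Riemann sum. This approximates $G_s$ uniformly by a finite sum
$$\sum_la_l(s)\,\kappa_l(\varphi)\,g(x^l).$$
Here $(\varphi,x^l)$ are coordinates on a subset $I_l\times D^+$ of one of the charts, $I_l$ is a compact interval, and $\kappa_l\in C_c^\infty(\operatorname{int}I_l)$. Fix these data.

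**Step 3: concentration in disjoint boxes.**

Subdivide each $I_l$ into intervals $I_{l,i}$ of length at most $\nu'$. Choose nondegenerate closed intervals $J_{l,i}\subset\operatorname{int}I_{l,i}$ that are pairwise disjoint as both $l$ and $i$ vary. Let $Q_{l,i}=J_{l,i}\times D^+$ in the coordinates $(\varphi,x^l)$, with $u$ an increasing affine function of $\varphi$. These boxes are disjoint, because $\varphi$ takes disjoint sets of values on them.

Regard $\chi_{l,i}$ as a function of $\varphi\in\mathbb R$, extended by 0 on the left and 1 on the right. Set
$$c_{l,i}=\int_{I_{l,i}}\kappa_l,\qquad R_l(\varphi)=\int_{-\infty}^{\varphi}\kappa_l-\sum_ic_{l,i}\,\chi_{l,i}(\varphi).$$
The function $R_l$ has compact support in $\operatorname{int}I_l$. Both $R_l$ and $c_{l,i}$ are $O(\nu')$. With $g=g(x^l)$,
$$\kappa_l\,g\,d\varphi=d(R_l\,g)+\sum_ic_{l,i}\,g\,d\chi_{l,i}-R_l\,dg .$$
Multiply by $a_l(s)$, sum over $l$, and put $\rho_{l,i}(s)=a_l(s)c_{l,i}$. The error $\sum_la_l(s)R_l\,dg$ and each form $\rho_{l,i}(s)\,dg$ are $O(\nu')$. For small $\nu'$ we obtain (3.1). ∎

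## 4. Gates

Let $Q\subset M$ be a box. Write covectors over $Q$ as $v\,du+y\,dx$, and put $Q^-=[-2,-1]\times D^+$.

**Definition.** A Lagrangian embedding $k:M\to T^*M$ with $\pi\circ k$ proper has a *gate in $Q$* if:

- **(G1)** over $Q^-$, its image lies in the zero section;
- **(G2)** $\mu(x,y)\ne0$ at every point of its image over $\{0\}\times P$.

**Proposition 4.1.** *Suppose $k$ has a gate in $Q$, and $|v|<\eta$ on its image over $Q$. Then there is an exact Lagrangian isotopy $K_\rho$, $\rho\in\mathbb R$, with $K_0=k$, that has the following properties.*

*It moves only points over $[-2,2]\times P$, and these points stay over that set. If $k(q)$ is a covector $v\,du+y\,dx$ over $Q$, then $K_\rho(q)$ is, at its own base point, a covector*
$$\rho\,g\,d\chi+v'\,du+y\,dx+e\,\rho\,dg,\qquad\text{with }|v'|\le2\eta,\ |e|\le1.\tag{4.1}$$

*Proof.* By (G2) and compactness, there is $0<\nu<1/4$ such that
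$$\mu\ne0\ \text{ on the image of $k$ over }[-\nu,\nu]\times P.\tag{4.2}$$
Let $h(u,v)=h_1(u)h_2(v)$, where $h_1,h_2$ are smooth, take values in $[0,1]$, and satisfy:

- $h_1=1$ on $[-1,-\nu]$, and $h_1=0$ outside $(-2,\nu)$;
- $h_2=1$ on $[-\eta,\eta]$, and $h_2=0$ outside $(-2\eta,2\eta)$.

Consider the Hamiltonians $g=g(x)$ and $hg=h(u,v)g(x)$ on $T^*Q$. The flow $\phi_g^\rho$ fixes $u,v,x$ and sends $y$ to $y-\rho\,dg$. The flow $\phi^\rho_{hg}$ fixes $x$, moves $(u,v)$ by $\phi_h^{\rho g(x)}$, and sends $y$ to $y-\rho\,h(u,v)\,dg$. By (2.1), both flows preserve $\mu$.

On the part of $k(M)$ over $Q$, define
$$\Psi_\rho(\xi)=\begin{cases}\phi^\rho_{hg}(\xi),&u(\xi)<-1/2,\\ \phi^\rho_g(\xi),&u(\xi)>-1.\end{cases}$$
The formulas agree on the overlap, since $h=1$ near those points. Hence $\Psi_\rho$ is a Lagrangian immersion.

*We claim that $\Psi_\rho$ is injective.* Each formula is injective on its own domain. So suppose that $\Psi_\rho(\xi)=\Psi_\rho(\xi')$ with $u(\xi)\le-1$ and $u(\xi')\ge-1/2$. Then $\xi$ and $\xi'$ have the same $x$ and the same $\mu$, and $\phi_h^{\rho g(x)}$ takes $(u,v)(\xi)$ to the different point $(u,v)(\xi')$. It follows that $g(x)\ne0$, so $x\in P$. It also follows that $dh\ne0$ at both points.

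Both points have $|v|<\eta$, so $h_1'\ne0$ at both. This forces
$$u(\xi)\in(-2,-1),\qquad u(\xi')\in(-\nu,\nu).$$
Now (G1) gives $\mu(\xi)=0$, whereas (4.2) gives $\mu(\xi')\ne0$. This contradiction proves the claim.

Over $Q$ set
$$K_\rho=\Psi_\rho\circ k+\rho\,d(\chi g).$$
This equals $k$ wherever $u\le-2$, or $u\ge2$, or $x\notin\operatorname{supp}g$. The remaining points stay over $[-2,2]\times P$. Extending by $k$ therefore gives a Lagrangian embedding of $M$.

Let $\tilde h(q)=h(k(q))$ on the first piece and $\tilde h(q)=1$ on the second. Then (4.1) holds with $e=\chi(u(K_\rho(q)))-\tilde h(q)$. On each piece the isotopy is a composition of Hamiltonian flows, which gives
$$\omega_0(\partial_\rho K_\rho,\,dK_\rho(\cdot))=d(e\,g).$$
The function $e\,g$ vanishes except at points lying over $[-2,2]\times P$. It extends by zero to a compactly supported function on $M$, so the isotopy is exact. ∎

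The key feature of (4.1) is that the bound on $v'$ is independent of $\rho$.

## 5. Proof of Theorem A

We concatenate several homotopies, smoothing the time parameter as usual. For the $C^0$ statement, fix the metric $d$ and a number $\epsilon>0$. For the rest of the theorem, the conditions involving $\epsilon$ can be ignored.

### 5.1. Lagrangian complements

Fix a compatible almost complex structure on $X$. Every totally real $n$-plane has a canonical Lagrangian complement, constructed as follows. An orthonormal basis of the plane defines a complex isomorphism $\mathbb C^n\to T_xX$. Write its polar decomposition as $\mathsf U\mathsf P$, with $\mathsf U$ unitary and $\mathsf P$ positive Hermitian. The Lagrangian plane $\mathsf U(i\mathbb R^n)$ does not depend on the basis. It is transverse to $\mathsf U\mathsf P(\mathbb R^n)$ because $\mathsf P$ is positive.

For a totally real injective bundle map $G$, let $E_G$ be this complement of its image. Define $\Delta_G:TL\to E_G$ by
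$$\omega(\Delta_G\xi,G\xi')=-\tfrac12\,\omega(G\xi,G\xi').\tag{5.1}$$
The maps $G+\sigma\Delta_G$ are injective, and $G+\Delta_G$ is Lagrangian. If $G$ is Lagrangian, then $\Delta_G=0$.

Apply (Gr), relative to a neighbourhood of $S_0$ and to the complement of a compact subset of $L$, moving points by less than $\epsilon$. At every stage append to the path $F^\sigma$ the path $F^1+\sigma\Delta_{F^1}$. This gives a homotopy of formal *Lagrangian* embeddings. Add its flux to $\beta_s$.

We may therefore assume that $f_s$ is totally real and that
$$F_s^\sigma=df_s+\sigma\Delta_{df_s}.\tag{5.2}$$

### 5.2. A cotangent model

Let $B=\{x\in D^+,\ |y|\le2,\ |z|\le2\}\subset J^1\mathbb R^{n-1}$. Lift the chart of Lemma 2.1 to symplectizations. For small $t_0$ we obtain a proper symplectic embedding
$$\iota:(0,t_0]\times B\to X,\qquad\iota^{-1}(f_s(L))=(0,t_0]\times\ell(D^+),$$
whose image has diameter less than $\epsilon$.

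The formula $f_s(t,x)=\iota(t,\ell(x))$ identifies $T^+=(0,t_0]\times D^+$ with a closed subset of $L$. For small $t_0$, this identification is independent of $s$ and the family is genuine near $T^+$. We may also choose a relatively compact open set $U\subset L$ with $\overline U\cap T^+=\emptyset$, such that all $\beta_s$ are supported in a compact subset of $U$.

Identify the symplectization of $J^1\mathbb R^{n-1}$ with $T^*(\mathbb R_{>0}\times\mathbb R^{n-1})$ by
$$(t,x,y,z)\mapsto(t,x;\,-z,\,-ty).$$
This map is symplectic, since it pulls $\lambda$ back to $t(dz-y\,dx)-d(tz)$.

Put $t_1=t_0/2$ and
$$T=(0,t_1)\times D,\qquad M=L\setminus(\{t_1\}\times D),\qquad X'=X\setminus\iota(\{t=t_1,\ x\in D\}).$$
The manifold $M$ is connected and noncompact, and $T$ is closed in $M$. Having removed the disc $\{t_1\}\times D$, we can flatten the embedding below it. Define
$$f_s^\flat(t,x)=\iota(t,x,0,0)\ \text{ on }T,\qquad f_s^\flat=f_s\ \text{ on }M\setminus T.$$
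These are proper embeddings $M\to X'$ with $(f_s^\flat)^*\omega=d\beta_s$.

Choose Lagrangian complements to $df_s^\flat$ that equal $E_{df_s}$ over $U$ and are tangent to the cotangent fibres of $\iota$ near $T$. This is possible because the Lagrangian complements of a Lagrangian plane form an affine space. Identify the complements with $T^*M$ by $\xi\mapsto\omega(\xi,df_s^\flat(\cdot))$.

Choose corresponding tubular neighbourhood maps, equal to $\iota$ over a neighbourhood of $T$. They pull $\omega$ back to forms that agree with $\omega_0+\pi^*d\beta_s$ at all points of the zero section, and identically over a neighbourhood of $T$. Apply Moser's argument with the fibrewise radial primitive. We obtain a neighbourhood $\mathcal N\subset T^*M$ of the zero section and a family of embeddings
$$\Theta_s:\mathcal N\to X',\qquad\Theta_s^*\omega=\omega_0+\pi^*d\beta_s .$$
They extend $f_s^\flat$, take the fibre directions along the zero section to the chosen complements, and equal $\iota$ over a neighbourhood of $T$.

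The set $\iota(\{t<t_1,\ x\in D\})$ is closed in $X'$, and its preimage under $f_s^\flat$ is $T$. Shrink $\mathcal N$ so that only points over $T$ map into this set, and so that $d(\Theta_s(\xi),f_s^\flat(\pi\xi))<\epsilon$. We can then add to $\mathcal N$ the open set
$$W=\{t<t_1,\ x\in\operatorname{int}D,\ |y|<2,\ |z|<2\},$$
putting $\Theta_s=\iota$ there. The maps $\Theta_s$ remain embeddings and satisfy the same distance estimate.

Now $f_s|_M=\Theta_s\circ k$, where $k:M\to\mathcal N$ is the zero section off $T$ and
$$k(t,x)=(t,\ell_x(x);\,-\ell_z(x),\,-t\ell_y(x))\quad\text{on }T.$$
The embedding $k$ is Lagrangian for $\omega_0$ and is independent of $s$. Any compactly supported isotopy of $k$ in $\mathcal N$ gives one of $f_s$ in $X$, because $f_s(L\setminus M)$ is disjoint from $X'$.

We next record how to carry the formal structure along. Put $\omega_{s,r}=\omega_0+r\,\pi^*d\beta_s$. Define bundle automorphisms of $T\mathcal N$ by
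$$A_s^\sigma\xi=\xi-\tfrac\sigma2\operatorname{vert}\big(d\beta_s(\pi_*\xi,\cdot)\big),$$
where $\operatorname{vert}$ regards a covector as a vertical vector. Direct substitution gives $(A_s^\sigma)^*\omega_{s,r+\sigma}=\omega_{s,r}$. Hence an $\omega_{s,r}$-Lagrangian embedding $\hat k:M\to\mathcal N$ determines the formal Lagrangian embedding
$$\big(\Theta_s\circ\hat k,\ \ d\Theta_s\circ A_s^{\sigma(1-r)}\circ d\hat k\big).\tag{5.3}$$
This is genuine if $r=1$ or $\beta_s=0$. It is also genuine at all points that $\hat k$ does not map over $U$. For $r=0$ and $\hat k=k$ it equals (5.2), by (5.1).

### 5.3. Opening the gates

Fix a Riemannian metric on $M$. Call a subset of $M$ *$a$-small* if its image under each $f^\flat_s$ has $d$-diameter at most $a$.

**Lemma 5.1.** *Let $Q_1,\dots,Q_m\subset U$ be disjoint $\epsilon$-small boxes. There is an exact $\omega_0$-Lagrangian isotopy $k^r:M\to\mathcal N$, $r\in[0,1]$, with $k^0=k$, such that:*

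1. *$k^1$ has a gate in every $Q_j$;*
2. *over $\overline U$, the image of $k^1$ is as close to the zero section as we wish;*
3. *every set $\{q,\pi k^r(q)\}$ is $3\epsilon$-small.*

*Proof.* **An isotopy of the base.** Let $J=(t_1/7,t_1/5)$ and choose distinct $b_1,\dots,b_m\in J$. Put
$$M_0=M\setminus\Big(\bigcup_jQ_j^-\ \cup\ \big(((0,t_1)\setminus J)\times D\big)\Big).$$
This open set is obtained from $L$ by removing finitely many disjoint closed solid cylinders, one of which is half-infinite. Each cylinder has a neighbourhood in which its complement is connected. Hence $M_0$ is connected.

Any two embeddings of a finite disjoint union of $(n-1)$-discs in a connected $n$-manifold are ambient isotopic. So there is a compactly supported isotopy of $M_0$ taking $(b_j,x)\in T$ to $(0,x)\in Q_j$, for all $j$ and all $x\in D$. Fix it.

For small $\nu>0$, let $\psi_r$ be the isotopy of $M$ that performs the following three motions in succession.

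- (i) Contract radially in $x$, preserving $t$, with support in $(t_1/8,t_1/4)\times\operatorname{int}D^+$. Arrange that $(t,x)$ goes to $(t,\nu x)$ for $t\in J$, $x\in D$.
- (ii) Apply the fixed isotopy of $M_0$.
- (iii) In each $Q_j$, move $(0,\nu x)$ to $(0,x)$ for $x\in D$, with support in $(-\frac12,\frac12)\times\operatorname{int}D^+$.

Then
$$\psi_1(b_j,x)=(0,x)\in Q_j\qquad(x\in D).\tag{5.4}$$
The support $\Sigma$ of this isotopy is compact, misses every $Q_j^-$, and meets $T$ only within $[t_1/8,t_1/4]\times D$.

For small $\nu$, all the sets $\psi_r(\{t\}\times D)$, $0<t<t_1$, are $3\epsilon$-small. Indeed, during (i) they lie in the $\epsilon$-small set $T^+\cap M$. During (ii), those with $t\notin J$ do not move, while the diameters of those with $t\in J$ tend uniformly to zero with $\nu$. During (iii), every point moves within an $\epsilon$-small set. Fix such a $\nu$.

**Thinning.** For $0<c<1/2$, choose a smooth function $\tau$ on $(0,t_1)$ with
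$$0<\tau\le t,\qquad0<\tau'\le2,\qquad\tau=t\ \text{ near both ends},\qquad\tau=ct\ \text{ on }[t_1/8,t_1/4].$$
Such a function exists for every $c$, since the interval near 0 on which $\tau=t$ may be arbitrarily short. This is where we use that the end is infinite.

Let $k_\tau$ be the zero section off $T$, and put
$$k_\tau(t,x)=(t,\ell_x(x);\,-\tau'(t)\ell_z(x),\,-\tau(t)\ell_y(x))\quad\text{on }T.$$
This is an embedding because $\tau,\tau'>0$. Its image lies in the union of $W$ and the zero section. On $T$ we have $k_\tau^*\lambda=-d(\tau\ell_z)$. Linear interpolation from $t$ to $\tau(t)$ therefore gives a compactly supported exact Lagrangian isotopy from $k$ to $k_\tau$ in $\mathcal N$.

**Dragging.** Continue with $\tilde\psi_r\circ k_\tau\circ\psi_r^{-1}$, where $\tilde\psi_r$ is the cotangent lift. This isotopy has compact support. It is exact because $\tilde\psi_r$ preserves $\lambda$, and $\psi_r$ changes the primitive $-\tau\ell_z$, extended by zero, only on a compact set. Let $k^r$ be the concatenation of thinning and dragging.

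Over the compact set $\Sigma\cup\overline U$, the map $k_\tau$ is $k$ scaled fibrewise by $c$. The lifts $\tilde\psi_r$ commute with this scaling and do not depend on $c$. So throughout the dragging, the image over $\Sigma\cup\overline U$ is within $O(c)$ of the zero section. The rest of the image does not move. For small $c$, the isotopy stays in $\mathcal N$ and (2) holds.

Over $Q_j^-$ the image remains the zero section, which is (G1). By (5.4), the points of the final image over $\{0\}\times D\subset Q_j$ have $(x,y)=(\ell_x,-cb_j\ell_y)$. Lemma 2.1(2) gives (G2).

Finally, during thinning $q$ and $\pi k^r(q)$ coincide or lie in a common disc $\{t\}\times D$. During dragging they coincide or lie in the image of such a disc under the base isotopy. This proves (3). ∎

### 5.4. Completion of the proof

We make the remaining choices in the following order.

1. Choose $\delta>0$ so that $\mathcal N$ contains all covectors of norm at most $3\delta$ over $\overline U$. Require also that subsets of $\overline U$ of diameter less than $\delta$ are $\epsilon$-small.
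2. Apply Proposition 3.1 to obtain $Q_j$, $\rho_j(s)$ and $H_s$.
3. Choose $\eta>0$ so that on each $Q_j$, every covector $v'du+y\,dx$ with $|v'|\le2\eta$ and $|y|\le\eta$ has norm less than $\delta$.
4. Apply Lemma 5.1. Arrange that the image of $k^1$ has norm less than $\delta$ over $\overline U$, and satisfies $|v|,|y|<\eta$ over each box.

For $r\in[0,1]$, apply Proposition 4.1 to $k^1$ in every box $Q_j$, with parameter $r\rho_j(s)$. The boxes are disjoint, so the result is embedded. Translate it by $r\,dH_s$ and call the result $K_{s,r}$. For each $s$, this is an exact $\omega_0$-Lagrangian isotopy in $T^*M$ starting at $k^1$. Put
$$k_{s,r}=K_{s,r}-r\beta_s .$$
Then
$$k_{s,r}^*(\lambda+r\pi^*\beta_s)=K_{s,r}^*\lambda,\tag{5.5}$$
so $k_{s,r}$ is an $\omega_{s,r}$-Lagrangian embedding.

Its image lies in $\mathcal N$. Indeed, by (4.1), its covectors over $Q_j$ have the form
$$(v'du+y\,dx)+e\,r\rho_j(s)\,dg_j-r\Big(\beta_s-dH_s-\sum_i\rho_i(s)g_i\,d\chi_i\Big).$$
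Each of the three terms has norm less than $\delta$. Over the rest of $U$, the covectors are those of $k^1$ plus the last term, so they have norm less than $2\delta$. Points not over $U$ do not move. Note also that $k_{s,r}=k^1$ for all $r$ whenever $\beta_s=0$.

Choose a smooth $\vartheta:S\to[0,1]$ that vanishes near $S_0$ and equals 1 near the closure of $\{s:\beta_s\ne0\}$. The required homotopy has two stages.

- First follow $k^{\vartheta(s)r}$, $r\in[0,1]$. These embeddings are Lagrangian for $\omega_{s,0}=\omega_0$.
- Then follow $k_{s,r}$ if $\vartheta(s)=1$, and stay constant otherwise. This is smooth in $s$, since $\beta_s=0$ near the closure of $\{\vartheta<1\}$.

Formula (5.3) turns both stages into a homotopy of formal Lagrangian embeddings. It starts at (5.2), is constant near $S_0$, and ends at genuine embeddings. This proves (1) and (2).

We have $\Theta_s^*\omega=d(\lambda+\pi^*\beta_s)$ and $k^*\pi^*\beta_s=\beta_s$. If $\vartheta(s)=1$, then by (5.5) the flux of the homotopy is
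$$\equiv K_{s,1}^*\lambda-k^*\lambda-\beta_s\equiv-\beta_s,$$
because $K_{s,1}$ is joined to $k$ by an exact isotopy. If $\vartheta(s)<1$, then $\beta_s=0$ and the homotopy is an exact Lagrangian isotopy. This proves (3).

For the $C^0$ statement, let $\hat k$ be any embedding occurring in the two stages. The second stage moves base points only within the boxes. By Lemma 5.1(3), every set $\{q,\pi\hat k(q)\}$ is therefore $4\epsilon$-small. We also have $d(\Theta_s,f_s^\flat\circ\pi)<\epsilon$ and $d(f_s^\flat,f_s)<\epsilon$. Including §5.1, every point stays within $7\epsilon$ of its initial position. Theorem A is proved. ∎

## 6. Proof of Theorem B

Fix $q_0\in L$. We delete $q_0$ from $L$ and an arc from $X$ so as to create a loose end.

**Step 1: making the family genuine near $q_0$.** Apply §5.1, followed by the Moser argument of §5.2 with $M=L$ and no flattening. This identifies $f_s$ with the zero section of $(\mathcal N,\omega_0+\pi^*d\beta_s)$.

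Any 1-form $\gamma$ with graph in $\mathcal N$ carries the formal structure
$$\xi\mapsto T\gamma(\xi)-\tfrac\sigma2\operatorname{vert}\big(d(\beta_s+\gamma)(\xi,\cdot)\big),$$
where $T\gamma$ is the tangent map of the section. This structure is genuine where $\beta_s+\gamma$ is closed.

Choose functions $h_s$, linear in $\beta_s$, with $dh_s=\beta_s$ at $q_0$. Put $\gamma_s=\zeta\,(dh_s-\beta_s)$, where $\zeta:L\to[0,1]$ equals 1 near $q_0$. If $\zeta$ has sufficiently small support, the graphs of $r\gamma_s$, $r\in[0,1]$, lie in $\mathcal N$. Move along these graphs. The flux is $\gamma_s$, so the new primitive is $\beta_s+\gamma_s$, which equals $dh_s$ near $q_0$.

Subtracting $dh_s$ from the primitive does not affect conclusion (3). We may thus assume that near $q_0$ the family is genuine and $\beta_s=0$.

**Step 2: a common point and arc.** The problem is unchanged if we compose $f_s$ with a smooth family of symplectomorphisms of $X$.

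On a small disc about $q_0$, the path $r\mapsto f_{rs}$ is a Lagrangian isotopy of a disc. It is therefore induced by a compactly supported Hamiltonian isotopy, depending smoothly on $s\in\mathbb D^j$. Composing with the inverse time-one maps, we may assume that $f_s=f_0$ near $q_0$.

Choose a small Darboux ball $B_0$ centred at $f_0(q_0)$ that meets $f_0(L)$ in its real disc. Choose a part $X_-=(0,t]\times Y$ of the negative end disjoint from $f_0(L)\cup B_0$. Let $\Gamma$ be a properly embedded half-line that:

- starts along a radius of $B_0$;
- continues along a segment from $\partial B_0$ to $\partial X_-$, with interior outside $B_0\cup X_-$;
- ends along $(0,t]\times\{y_0\}$, where $y_0$ lies outside some overtwisted disc;
- meets $f_0(L)$ only at its initial point.

By smooth isotopy extension, $f_s=\Xi_s\circ f_0$ for a family of compactly supported diffeomorphisms $\Xi_s$. We take $\Xi_0=\mathrm{id}$, and $\Xi_s=\mathrm{id}$ near $f_0(q_0)$.

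The isotopy of arcs $r\mapsto\Xi_{rs}|_\Gamma$ is induced by a compactly supported Hamiltonian isotopy that is the identity near $f_0(q_0)$. Indeed, the velocity prescribes the differential of the Hamiltonian at points of the arc. Integration from the negative end then prescribes its values there. These data extend, smoothly in $(s,r)$, to a compactly supported function that is constant near the initial point.

Compose $f_s$ with the inverse time-one maps. We may now assume that $f_s^{-1}(\Gamma)=\{q_0\}$ for every $s$. Thus
$$f_s:L\setminus\{q_0\}\to X\setminus\Gamma\tag{6.1}$$
is a family in the sense of §1, and the $\beta_s$ have a common compact support in $L\setminus\{q_0\}$.

**Step 3: the loose end.** Near $X_-\cup\Gamma\cup B_0$, choose a primitive of $\omega$ that equals $t\alpha$ near $X_-$ and is radial near $B_0$. We may assume that its integral over the connecting segment is zero. To arrange this, add the differential of a function that vanishes near $X_-$ and is constant near $B_0$.

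Attach a thin Weinstein 1-handle inside $X$ along this segment ([W]; the embedded form is [EM, Lemma 3.1]). This changes the primitive only near the segment. It produces a closed domain $X_1\supset X_-\cup\Gamma\cup B_0$ whose Liouville field points outward along $\partial X_1\cong Y\#S^{2n-1}$. The field has two zeros, at the centres of the ball and the handle. The union of their stable manifolds is $\Gamma$, and every other trajectory reaches $\partial X_1$.

The Liouville flow therefore identifies $X_1\setminus\Gamma$ with the negative symplectization $(0,1]\times\partial X_1$. This is a closed subset of $X\setminus\Gamma$. The field is still radial along $f_0(L)\cap X_1$. Hence $f_0(L\setminus\{q_0\})\cap X_1$ is the cylinder over a Legendrian sphere in the $S^{2n-1}$ summand.

The complement of this sphere contains an overtwisted disc. A connected Legendrian with overtwisted complement is loose ([MNPS, Theorem 1.1] together with [BEM]; see also [CMP]). So (6.1) has a loose end.

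Apply Theorem A to (6.1). The resulting homotopy has compact support in $L\setminus\{q_0\}$ and takes values in $X\setminus\Gamma$. It therefore extends over $q_0$ to a homotopy of formal Lagrangian embeddings of $L$ satisfying (1)–(3). ∎

## 7. Proofs of the corollaries

**Corollary 1.** A Hamiltonian isotopy gives a formal isotopy with flux $\equiv0$.

Conversely, let $f_s$, $s\in[0,1]$, be a formal isotopy, constant near its endpoints, whose flux is $dh$ with $h$ compactly supported. Choose a function $\vartheta(s)$ equal to 0 near 0 and to 1 near 1, and put
$$\beta_s=\mathrm{Fl}\big((f_a)_{0\le a\le s}\big)-\vartheta(s)\,dh .$$
Then $d\beta_s=f_s^*\omega$, and $\beta_s=0$ near the endpoints. Theorem A or B gives a Lagrangian isotopy $f_{s,1}$ from $f_0$ to $f_1$. By homotopy invariance of flux,
$$\mathrm{Fl}\big((f_{a,1})_{0\le a\le s}\big)\equiv\beta_s+\mathrm{Fl}(f_{s,\bullet})\equiv0$$
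for every $s$. The isotopy is exact, hence Hamiltonian. ∎

**Corollary 2.** It suffices to deform any family over $\mathbb D^j$, $j\geq 0$, with boundary in the smaller space, into that space relative to the boundary. By smoothing and inserting a collar, we may assume that the family is smooth and lies in the smaller space near $\partial\mathbb D^j$.

For (a), choose a compactly supported primitive $\beta_0$ of $f_0^*\omega$, and put $\beta_s=\beta_0+\mathrm{Fl}(r\mapsto f_{rs})$. Multiply by a function of $s$ that vanishes near the boundary and equals 1 outside the collar. We still have $d\beta_s=f_s^*\omega$, because $f_s^*\omega=0$ in the collar. Now apply the theorem.

For (b), write $f_s^*\theta-\gamma=dh_s$ in the collar, with $h_s$ compactly supported. If $L$ is closed, normalize $h_s$ to vanish at a fixed point. Then $h_s$ is unique and smooth in $s$. Use a cutoff in $s$ to extend it from a smaller collar to the whole disc. Apply the theorem with $\beta_s=f_s^*\theta-\gamma-dh_s$. By conclusion (3),
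$$f_{s,1}^*\theta\equiv f_s^*\theta-\beta_s\equiv\gamma .$$
So the final family lies in the smaller space. ∎

**Corollary 3.** Extend both caps by the cone over their boundary. This gives Lagrangians $L_0,L_1\subset\mathbb C^n\setminus\{0\}$ with a loose end. On each of them, the radial Liouville form has a primitive that vanishes on the conical part, because the boundary is connected. Hence the formal isotopy has flux $\equiv0$.

By Corollary 1, a Hamiltonian isotopy with compact support in $\mathbb C^n\setminus\{0\}$ takes $L_0$ to $L_1$. Conjugate it by a dilation with large factor $R$. The result takes $RL_0$ to $RL_1$ and is supported outside $B^{2n}$.

Finally, the families $rL_i$, $1\le r\le R$, are constant as submanifolds near $B^{2n}$. They are generated by multiples of the rescaled primitives, which vanish there. So they too are induced by Hamiltonian isotopies with compact support outside $B^{2n}$. Concatenating gives the required isotopy from $L_0$ to $L_1$. ∎
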